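\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\BB}{\mathbb B}
\newcommand{\PP}{\mathbb P}
\newcommand{\Dt}{\partial_t}
\newcommand{\eb}{\varepsilon}
\newcommand{\divv}{\operatorname{div}}
\newcommand{\Ree}{\operatorname{Re}}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\title[Navier--Stokes equations with a prescribed attractor]{Large dispersion, small-scale forcing and attractors: prescribing the global dynamics of the 2D Navier--Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
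The inverse problem for the global attractor of the Navier--Stokes equations on the square two-dimensional torus is studied. Every smooth vector field on a ball which points inward at the boundary is shown to be, up to an arbitrarily small perturbation and a scaling of time, an inertial form of these equations for a suitable time-independent force. The statement is global: every solution, however large its initial data, is exponentially asymptotic to a trajectory of this field. In particular, there are open sets of forces for which no steady or periodic flow is stable, and an open dense set of initial data is attracted to a single Anosov attractor of arbitrarily high dimension. The dynamics is first built from the resonances of an equation with a large dispersion term. That term is then produced by small-scale forcing, with a dissipative estimate which is uniform in the small scale.
\end{abstract}
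\maketitle
\tableofcontents

\section{Introduction}\label{s0}
The long-time behaviour of a viscous fluid under a steady force is a classical meeting point of hydrodynamics and the theory of dynamical systems. In two dimensions, all solutions approach a compact global attractor of finite dimension, see \cite{BV,CF,tem}. Much less is known about the motion on this attractor. Ruelle and Takens \cite{RT} proposed that turbulent regimes correspond to strange attractors. Kolmogorov asked whether some, or even all, of the minimal attractors have large dimension at large Reynolds numbers, see \cite{AK} and also the problem list \cite{yud}. Whether the dynamics on the torus always reduces to an inertial manifold in the sense of \cite{FST} is also open, see \cite{KZ}. To our knowledge, the forces for which the fate of \emph{every} solution is understood are essentially those with a one-point attractor, such as small forces and the first-mode forces of Marchioro \cite{mar}.

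Complicated dynamics has been found in parts of the phase space. The recent preprint \cite{chaos} constructs a homoclinic tangle for the Navier--Stokes equations on the torus and deduces that the global attractor has positive topological entropy. Using Pol\'a\v cik's method of realization of vector fields \cite{pol}, Vakulenko \cite{vak1,vak2} obtained arbitrary hyperbolic dynamics on locally attracting manifolds of two convection models. Torres de Lizaur \cite{TdL} realized perturbations of arbitrary flows in the Euler equations on manifolds of high dimension. Constructions of this kind leave the rest of the phase space uncontrolled, and they do not exclude that most solutions settle down to a laminar state. Entire global attractors have been prescribed for scalar parabolic equations on an interval \cite{FR}, whose dynamics is gradient.

Our purpose is to prescribe the entire global attractor of the equations
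\begin{equation}\label{0.ns}
\Dt u+(u\cdot\nabla)u+\nabla p=\nu\Delta u+f,\qquad \divv u=0,\qquad x\in\mathbb T^2=(\R/2\pi\Z)^2,
\end{equation}
where $u$ and $f$ have zero mean and $f$ does not depend on time. Let $X$ be any smooth vector field on the closed unit ball $\BB\subset\R^d$ which points strictly inward at the boundary. We prove in Theorem \ref{Th5.main} that, for a suitable trigonometric polynomial $f$, \emph{problem \eqref{0.ns} has a $d$-dimensional inertial manifold, attracting all solutions, on which it reduces to a vector field arbitrarily $C^r$-close to $X$}, up to a scaling of time. As a consequence, for every $m$ there is an open set of forces for which the only minimal attractor is chaotic, has dimension at least $m$ and attracts an open dense set of initial data, see Corollary \ref{Cor5.anosov}.

The starting point is an idea of Kostianko, Titi and Zelik \cite{KTZ}. A large dispersion term leaves the energy estimate intact but removes all non-resonant interactions, so the whole attractor may be governed by an explicit system of ODEs. Equation \eqref{0.ns} has no such term, and we therefore pass through the larger family
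\begin{equation}\label{0.aka}
\Dt u+(u\cdot\nabla)u+\nabla p=\nu\Delta u+\divv(\alpha(x)u)+g,\qquad\divv u=0,
\end{equation}
in which $\alpha(x)u$ is a stress depending linearly on the velocity. The proof has three steps.

{\bf Step I} (resonances). A large constant $\alpha$ gives a dispersion law which we choose to vanish on three lattice lines. For arithmetic reasons, infinitely many triads on these lines exchange no energy with other modes in the averaged equation. A small variable part of $\alpha$ links them into a circuit whose global dynamics is close to that of $X$. The triads act like the rotor gates of Tao \cite{tao}, and the circuit approximates $X$ as a recurrent neural network does, cf.\ \cite{FN}.

{\bf Step II} (small-scale forcing). A force of wavelength $1/K$ generates a stress of the above type as $K\to\infty$. This is the anisotropic kinetic alpha effect of Frisch, She and Sulem \cite{FSS}, but we need it for all initial data, and the usual absorbing ball has radius of order $K^{7/4}$. Our main estimate, Theorem \ref{Th4.dis}, gives an absorbing ball of radius independent of $K$, provided that the generated stress is weak.

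{\bf Step III} (iteration). That estimate holds for \eqref{0.aka} however large the dispersive part of $\alpha$ is. Hence $\alpha$ can be removed in finitely many small portions, each being replaced by a force on a new, much smaller scale.

Section \ref{s1} contains the notation and the computation of resonances. In Section \ref{s2} we formulate a property of semigroups which determines the global attractor and survives all our limits. Steps I, II and III are carried out in Sections \ref{s3}, \ref{s4} and \ref{s5} respectively.

\section{Preliminaries}\label{s1}
The substitution $u(t)=\nu\tilde u(\nu t)$ allows us to take $\nu=1$. Let $H$ be the space of real, divergence-free, zero-mean $L^2$ vector fields on $\mathbb T^2$, and let $\|\cdot\|$ be the $L^2$-norm for the normalized measure. We put $V=H\cap H^1$, with norm $\|\nabla u\|\ge\|u\|$, and denote its dual by $V'$. Further, $\PP$ is the Leray projector, $A=-\Delta$ and $B(u,v)=\PP(u\cdot\nabla v)$. Recall that
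\begin{equation}\label{1.B}
\begin{gathered}
\|B(u,v)\|_{V'}\le\|u\|_{L^4}\|v\|_{L^4}\le C\|u\|_{H^{1/2}}\|v\|_{H^{1/2}},\\
\langle B(u,v),v\rangle=0,\qquad\langle B(u,u),Au\rangle=0.
\end{gathered}
\end{equation}
We write $k^\perp=(-k_2,k_1)$, $k\times l=k^\perp\cdot l$ and $e_k=\nabla^\perp e^{ik\cdot x}$. For $u=\sum_{k\ne0}\psi_ke_k$, $\psi_{-k}=\bar\psi_k$, we have
\begin{equation}\label{1.b}
-B(u,u)=\frac12\sum_{k+l\ne0}b(k,l)\psi_k\psi_le_{k+l},\qquad b(k,l)=\frac{(k\times l)(|l|^2-|k|^2)}{|k+l|^2},
\end{equation}
and $|b(k,l)|\le2|k||l|$.

Let $\mathfrak M$ be the real vector space of operators $Mu=\PP\divv(\alpha(x)u)$, where $\alpha$ is a trigonometric polynomial whose values are linear maps from $\R^2$ to the symmetric traceless matrices. These operators are bounded from $H$ to $V'$ and from $V$ to $H$. In Fourier variables,
\begin{equation}\label{1.M}
Me_k=\sum_{p\ne-k}\frac{i\tau_p(k+p,k)}{|k+p|^2}e_{k+p},\qquad \tau_p(k',k)=(k')^\perp\cdot\big(\hat\alpha_pk^\perp\big)k'.
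\end{equation}
Subject to $\tau_{-p}=\bar\tau_p$, the symbol $\tau_p$ can be any complex linear combination of products of $k_1'k_2'$ or $(k_1')^2-(k_2')^2$ with a linear form in $k$.

We work with the equations
\begin{equation}\label{1.eq}
\Dt u+Au+B(u,u)=Mu+g+\kappa J(u),\qquad\kappa\in\{0,1\},
\end{equation}
where $M\in\mathfrak M$ and $g\in H$. The case of interest is $\kappa=0$, and the term $J$ only serves as a cut-off. It depends on finitely many Fourier coefficients of $u$, takes values in a finite-dimensional space of trigonometric polynomials, and is bounded with all its derivatives.

A smooth map between Banach spaces is called \emph{regular} if it is bounded on bounded sets together with each of its derivatives. \emph{Regular convergence} means uniform convergence of the map and of each derivative on bounded sets. By the Landau--Kolmogorov inequality along lines, regular convergence follows from uniform convergence on bounded sets and uniform bounds there for all derivatives.

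\begin{lemma}\label{Lem1.wp}
Let $t_1>0$ and $\mathcal W=L^2(0,t_1;V)\cap H^1(0,t_1;V')$. The map
$$
\mathcal F(u)=\big(u(0),\ \Dt u+Au+B(u,u)-Mu-\kappa J(u)\big)
$$
is a bijection of $\mathcal W$ onto $H\times L^2(0,t_1;V')$, and $\mathcal F$, $\mathcal F^{-1}$ are regular. If maps $\mathcal G_j:\mathcal W\to L^2(0,t_1;V')$ tend to zero regularly, then, for bounded $u_0$ and large $j$, the equations $\mathcal F(u)=(u_0,g+\mathcal G_j(u))$ have solutions which converge regularly, as functions of $u_0$, to $\mathcal F^{-1}(u_0,g)$.
\end{lemma}
\begin{proof}
The space $\mathcal W$ embeds in $C([0,t_1];H)\cap L^4(0,t_1;H^{1/2})$, so $\mathcal F$ is regular. The standard energy estimates \cite{CF,tem} show that $\mathcal F$ and $D\mathcal F(u)$ are invertible, with bounds on bounded sets. For the linearized equation one uses $|\langle B(v,u),v\rangle|\le C\|v\|\|\nabla v\|\|\nabla u\|$. The inverse function theorem then gives the regularity of $\mathcal F^{-1}$. The last assertion is the contraction principle for $u=\mathcal F^{-1}(u_0,g+\mathcal G_j(u))$.
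\end{proof}

Next we introduce the dispersion operator
\begin{equation}\label{1.D}
De_k=i\omega(k)e_k,\qquad\omega(k)=\frac{k_2(16k_1^2-9k_2^2)}{|k|^2}.
\end{equation}
It is skew-adjoint and commutes with $A$. It belongs to $\mathfrak M$, because the numerator equals $9k_2(k_1^2-k_2^2)+7k_1(k_1k_2)$. The function $\omega$ vanishes exactly on the three lines spanned by
$$
\eta_1=(3,4),\qquad\eta_2=(3,-4),\qquad\eta_3=(-6,0),\qquad\eta_1+\eta_2+\eta_3=0.
$$
A \emph{resonant triad} consists of three non-collinear lattice vectors with zero sum whose frequencies $\omega$ also have zero sum. Collinear vectors do not interact, by \eqref{1.b}. An odd prime $n\equiv\pm2\pmod5$ will be called \emph{good}. There are infinitely many good primes.

\begin{lemma}\label{Lem1.res}
1) If a resonant triad contains a vector of $\R\eta_3$, then its other two vectors have equal lengths.

2) If $n$ is good and a resonant triad contains $n\eta_1$ or $n\eta_2$, then it is $\{n\eta_1,n\eta_2,n\eta_3\}$.
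\end{lemma}
\begin{proof}
Write the triad as $\{p,k,-k'\}$, where $\omega(p)=0$, $k'=k+p$ and $\omega(k')=\omega(k)$. In case 1) we have $k_2'=k_2\ne0$, and the claim follows from $\omega(k)=16k_2-25k_2^3/|k|^2$.

In case 2), the reflection $k_2\to-k_2$ lets us assume that $p=n\eta_1$. Put $a=2k_1-k_2$ and $c=k_1+2k_2$, and define $a',c'$ in the same way from $k'$. Then
$$
\omega(k)=(4k_1-3k_2)\Big(\frac{5c^2}{a^2+c^2}-1\Big).
$$
The first factor is non-zero and is the same for $k$ and $k'$. As $k$ and $k'$ are not parallel, resonance means $ac'+a'c=0$. Since $a'-a=2n$ and $c'-c=11n$, the integers $a_*=(a+a')/2$ and $c_*=c+c'$ satisfy
$$
a_*c_*=11n^2.
$$
The identity $2a+c=5k_1$ gives $c_*\equiv a_*\pmod5$, whence $a_*^2\equiv n^2\equiv-1\pmod 5$. On the other hand, $a_*=\pm11^in^j$ with $j\le2$, so $a_*^2\equiv(-1)^j$. Thus $j=1$. The solutions $(a_*,c_*)=\pm(n,11n)$ give $k=0$ or $k'=0$. The solutions $\pm(11n,n)$ give $k=n\eta_2$ or $k=n\eta_3$.
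\end{proof}

The last lemma of this section is a version of the approximation theorem for neural networks, with a bound on the whole space.

\begin{lemma}\label{Lem1.net}
For every $F_0\in C_0^\infty(\R^d,\R^d)$ there is a constant $C_0$ with the following property. On any ball and in any $C^m$-norm, $F_0$ can be approximated arbitrarily well by finite sums
\begin{equation}\label{1.net}
F(q)=\sum_{j=1}^Nc_j\frac{\ell_j(q)}{1+\ell_j(q)^2},\qquad c_j\in\R^d,\quad \ell_j:\R^d\to\R\ \text{affine},
\end{equation}
which satisfy $\sup_{\R^d}|F|\le C_0$.
\end{lemma}
\begin{proof}
Riemann sums of the Fourier integral approximate $F_0$ on the ball by finite sums $\sum c_j\cos\ell_j(q)$ with $\sum|c_j|\le C_0/2$, where $C_0$ depends only on $F_0$. The function $s/(1+s^2)$ belongs to $H^{m+1}(\R)$, and its Fourier transform is non-zero almost everywhere. Its translates therefore span a dense subspace of $H^{m+1}(\R)\subset C_b^m(\R)$. Approximating a cut-off cosine, we get combinations of translates which are close to $\cos s$ on any given interval and are bounded by $2$ on $\R$. It remains to substitute them for the cosines.
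\end{proof}

\section{Global attractors}\label{s2}
From now on we fix $r\ge1$ and a smooth vector field $X$ on $\BB$ pointing strictly inward. We extend $X$ to $\R^d$ so that $X(q)\cdot q<0$ for $|q|\ge1$ and $X(q)=-q$ for $|q|\ge2$. We also fix a smooth field $\mathcal R$ supported in $\{3<|q|<5\}$ such that $(X+\mathcal R)\cdot q>0$ for $|q|=4$. Let $\varphi_t^\kappa$ be the flow of $X+\kappa\mathcal R$.

\begin{definition}\label{Def2.model}
A pair of continuous semigroups $S^0(t),S^1(t)$ on a Hilbert space is an \emph{$\eb$-model} if there are $T>0$, a Hilbert space $Z$ and global coordinates $(q,\zeta)\in\R^d\times Z$, regular together with their inverse, such that the following holds with $\mathcal D=\{|q|<7,\ \|\zeta\|<1\}$:

a) the two semigroups have the same trajectories in the region $|q|<3$;

b) $\sup_{t\in[1,2]}\|S^\kappa(tT)-(\varphi_t^\kappa,0)\|_{C^{r+2}(\mathcal D)}<\eb$ for $\kappa=0,1$, where $(\varphi_t^\kappa,0)$ is the map $(q,\zeta)\mapsto(\varphi^\kappa_t(q),0)$;

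c) every bounded set is mapped into $\mathcal D$ by $S^0(t)$ for some $t$.
\end{definition}

We always take $\eb<1/4$. Since $7/e+1/4<3$, iteration of b) gives
\begin{equation}\label{2.trap}
S^0(t)\mathcal D\subset\{|q|<3,\ \|\zeta\|<\eb\},\quad S^1(t)\mathcal D\subset\{|q|<6,\ \|\zeta\|<\eb\},\quad t\ge T.
\end{equation}

\begin{lemma}\label{Lem2.open}
Let $(S^0,S^1)$ be an $\eb$-model and let the pairs $(S_j^0,S_j^1)$ satisfy a) in the same coordinates. Assume that $S_j^\kappa(t)\to S^\kappa(t)$ regularly, uniformly for $t$ in compact subsets of $(0,\infty)$, and that the $S^0_j$ have a common bounded absorbing set $\mathcal B$. Then $(S_j^0,S_j^1)$ is an $\eb$-model for large $j$.
\end{lemma}
\begin{proof}
Condition b) is a strict inequality. By c) and \eqref{2.trap}, there is $t_1>0$ with $S^0(t_1)\mathcal B\subset\{|q|<3,\|\zeta\|<\eb\}$. Hence $S_j^0(t_1)\mathcal B\subset\mathcal D$ for large $j$.
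\end{proof}

We shall use the classical theorem on attracting invariant graphs in the following form, see \cite{HPS} and \cite[Part I]{NS}. Let $\phi$ be a diffeomorphism of $\R^d$ such that all derivatives of positive order of $\phi^{\pm1}$ are bounded. Let a map $\mathsf S$ of the strip $\R^d\times\{\|\zeta\|<1\}$ be $C\eb$-close to $(\phi,0)$ in $C^{r+2}$. If $\eb$ is small, depending only on $\phi$, $r$ and $C$, then:
\begin{itemize}
\item $\mathsf S$ restricts to a diffeomorphism of a graph $\mathcal M=\{\zeta=h(q)\}$, where $\|h\|_{C^r}\to0$ as $\eb\to0$;
\item $\mathcal M$ contains every point with an infinite backward orbit in the strip;
\item there is a continuous retraction $\Pi$ of the strip onto $\mathcal M$ such that, for $w=(q,\zeta)$ and $w'=(q',\zeta')$,
\end{itemize}
\begin{equation}\label{2.phase}
\|\mathsf S^jw-\mathsf S^j\Pi w\|\le C2^{-j}\|\zeta-h(q)\|,\qquad \Pi w=\Pi w'\ \Rightarrow\ |q-q'|\le\tfrac12\|\zeta-\zeta'\|.
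\end{equation}

\begin{proposition}\label{Prop2.im}
For every $\eb_0>0$ there is $\eb=\eb(X,r,\eb_0)>0$ with the following property. For every $\eb$-model there are a $C^r$ embedding $\iota$ of $\BB$ into the phase space and an inward pointing field $Y$ with $\|Y-X\|_{C^r(\BB)}<\eb_0$, whose flow we denote by $\varphi^Y_t$, such that:

1) $S^0(t)\iota(q)=\iota(\varphi^Y_{t/T}(q))$ for $q\in\BB$, $t\ge0$.

2) There are $C,c>0$ such that, for every $u_0$, there exist $t_0\ge0$ and $q\in\BB$ with
$$
\|S^0(t_0+t)u_0-S^0(t)\iota(q)\|\le Ce^{-ct},\qquad t\ge0.
$$
The time $t_0$ is bounded on bounded sets of initial data.

3) The global attractor of $S^0$ is $\iota(\mathcal A_Y)$, where $\mathcal A_Y=\bigcap_{t\ge0}\varphi_t^Y(\BB)$.

4) Suppose that the maps $S^0(t)$ are smooth and their derivatives have dense range. If a compact invariant set $\mathcal N$ of $Y$ is asymptotically stable and its basin is dense in $\BB$, then $\iota(\mathcal N)$ is asymptotically stable and its basin is open and dense in the phase space.
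\end{proposition}
\begin{proof}
Rescale time so that $T=1$. Take a cut-off $\chi(q)$ equal to $1$ for $|q|\le6$ and supported in $|q|<7$. We apply the quoted theorem to
$$
\mathsf S=(\varphi_1^1,0)+\chi(q)\big(S^1(1)-(\varphi_1^1,0)\big).
$$

We first pass from discrete to continuous time. Let $w\in\mathcal M$ have $|q|\le4$, and let $w_{-j}\in\mathcal M$ be its backward orbit. The map $\varphi^1_{-1}$ sends the closed ball of radius $4$ into its interior. Thus, for small $\eb$, all $w_{-j}$ have $|q|\le4$, and they form an orbit of $S^1(1)$. For $t\ge0$, the points $S^1(t)w_{-j}=S^1(t+1)w_{-j-1}$ lie in the region $\chi=1$ by \eqref{2.trap}. They form a backward orbit of $\mathsf S$, so $S^1(t)w\in\mathcal M$.

Let $\tilde\varphi_t(q)$ be the first coordinate of $S^1(t)(q,h(q))$. Writing this point as $S^1(t+1)w_{-1}$ and using b), we see that $\tilde\varphi_t$ is $C^r$-close to $\varphi_t^1$ on $|q|\le4$, uniformly in $t\in[0,1]$. For $|q|\le2$ and $t\le1$ these trajectories stay in $|q|<3$, so they are also trajectories of $S^0$.

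To get closeness of the vector fields, we average the coordinate in time. Put
$$
\Theta=\frac1\tau\int_0^\tau\varphi_t^0\,dt,\qquad\tilde\Theta=\frac1\tau\int_0^\tau\tilde\varphi_t\,dt,\qquad\Psi=\Theta^{-1}\circ\tilde\Theta,
$$
where $\tau=\tau(X)<1$ is so small that $\Theta$ is a diffeomorphism of $\R^d$. Then $\Psi$ is $C^r$-close to the identity on $|q|\le2$. As long as a trajectory stays in this ball, we have $\frac d{dt}\tilde\Theta(\tilde\varphi_tq)=\tau^{-1}(\tilde\varphi_\tau-\mathrm{id})(\tilde\varphi_tq)$. Hence $\xi=\Psi(\tilde\varphi_tq)$ solves
$$
\dot\xi=Y(\xi):=\tau^{-1}D\Theta(\xi)^{-1}(\tilde\varphi_\tau-\mathrm{id})(\Psi^{-1}\xi).
$$
The same expression with $\varphi^0_\tau$ and the identity in place of $\tilde\varphi_\tau$ and $\Psi$ equals $X$. So $Y$ is $C^r$-close to $X$ on $|\xi|\le3/2$, and $Y\cdot\xi<0$ for $1\le|\xi|\le3/2$. This proves 1) with $\iota=(\mathrm{id},h)\circ\Psi^{-1}$.

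By c), \eqref{2.trap} and a), every trajectory of $S^0$ eventually coincides at integer times with an orbit of $\mathsf S$. There is $c_1>0$ such that $|\varphi_1^0(q)|\le\max(1,|q|)-c_1$ for $|q|\le7$. By b), the orbit therefore enters the region $|q|\le1$ and stays there. The orbit on $\mathcal M$ given by \eqref{2.phase} then enters $\iota(\{|\xi|\le3/2\})$, and later $\iota(\BB)$. All these times are bounded on bounded sets. Together with the Lipschitz bound in b), this gives 2). Every bounded strictly invariant set lies in $\mathcal M\cap\{|q|\le1\}$, and hence in $\iota(\mathcal A_Y)$. This gives 3).

In 4), asymptotic stability, and with it openness of the basin, follows from \eqref{2.phase}. To prove density, take any $u_0$, and $t$ so large that a neighbourhood of $u_0$ is mapped into $\mathcal D$ by $S^0(t-1)$. Since $DS^0(t)(u_0)$ has dense range, there are arbitrarily small $d$-dimensional discs through $u_0$ which $S^0(t)$ maps onto graphs over $q$ with Lipschitz constant at most $1$. By \eqref{2.phase}, $\Pi$ is injective on such a graph. Its image is then open in $\mathcal M$ by invariance of domain. A high iterate of this image is open and meets $\iota(\operatorname{int}\BB)$, so it meets the basin of $\iota(\mathcal N)$. Hence the disc meets this basin as well.
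\end{proof}

\section{The limit $L\to\infty$}\label{s3}
In this section we find an $\eb$-model among the equations
\begin{equation}\label{3.L}
\Dt u+Au+B(u,u)=LDu+\delta M_0u+g+\kappa J(u),
\end{equation}
where $L$ is large and $\delta$ is small. The force $g$ and the values of $J$ will belong to $\ker D$, and $J$ will depend only on the component of $u$ in $\ker D$. As in \cite{KTZ}, see also \cite{BMN}, we conjugate by the group $e^{tLD}$ and average in time. This leads to
\begin{equation}\label{3.av}
\Dt u+Au+\widehat B(u,u)=\delta\widehat M_0u+g+\kappa J(u).
\end{equation}
Here $\widehat B(u,u)$ retains only the resonant triads in \eqref{1.b}, and $\widehat M_0$ retains only the terms of \eqref{1.M} with $\omega(k+p)=\omega(k)$. The group is isometric in every $H^s$. Therefore the conjugated and the averaged bilinear operators satisfy the $H^{1/2}$ bound and both identities in \eqref{1.B}. Lemma \ref{Lem1.wp} applies to them, with bounds independent of $L$.

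Take $c_j$, $\ell_j$ as in \eqref{1.net}, and distinct good primes $s_1,\dots,s_d,n_1,\dots,n_N$. The vectors $\pm n\eta_i$ with $n$ among these primes are called \emph{active}, and all others \emph{passive}. We rescale the Fourier coefficients as follows:
$$
\tilde\psi_k=\begin{cases}\delta^2\psi_k,&k=\pm n_j\eta_1,\ \pm n_j\eta_2,\\ \delta\psi_k,&k=\pm s_i\eta_1,\ \pm s_i\eta_2,\\ \psi_k,&k=\pm n_j\eta_3,\\ \delta^{-1}\psi_k,&\text{otherwise}.\end{cases}
$$
Then we set
$$
q_i=\Ree\tilde\psi_{s_i\eta_1},\qquad x_j=\tilde\psi_{n_j\eta_1},\qquad y_j=\tilde\psi_{-n_j\eta_2},\qquad z_j=\tfrac{264}{625}\tilde\psi_{n_j\eta_3},
$$
and denote by $v\in H$ the remaining orthogonal component of $\sum\tilde\psi_ke_k$. Let $\Gamma=\operatorname{diag}(25s_i^2)$ and $T>0$.

\begin{lemma}\label{Lem3.circ}
One can choose $M_0\in\mathfrak M$ independent of $\delta$, a trigonometric polynomial $g$ and a map $J$ so that, in the rescaled variables, the solution operators of \eqref{3.av} converge regularly as $\delta\to0$, uniformly on bounded time intervals, to those of the system
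\begin{equation}\label{3.circ}
\begin{cases}
\dot q=-\Gamma q+\sum_jc_j\Ree y_j+\kappa T^{-1}\mathcal R(q),\\
\dot z_j=36n_j^2\,(\ell_j(q)-z_j),\\
\dot x_j=25n_j^2\,(1-x_j-\bar z_jy_j),\qquad\dot y_j=25n_j^2\,(z_jx_j-y_j),\\
\dot v+Av=\Omega(z)v.
\end{cases}
\end{equation}
The operator $\Omega(z)$ is skew-symmetric and real-linear in $z$. It couples only pairs of modes $k=(\pm3n_j,k_2)$, and on such a pair its norm is at most $C|k|^2|z_j|$. Moreover, for $\kappa=0$ and small $\delta$, the rescaled equations have a common absorbing ball.
\end{lemma}
\begin{proof}
We begin with the nonlinearity. By Lemma \ref{Lem1.res}, a resonant triad containing an active vector is of one of two kinds.

The first kind is $\pm\{n\eta_1,n\eta_2,n\eta_3\}$. Here
$$
b(n\eta_1,n\eta_3)=-b(n\eta_2,n\eta_3)=\tfrac{264}{25}n^2,\qquad b(n\eta_1,n\eta_2)=0.
$$
For $n=n_j$ this gives the quadratic terms in the third line of \eqref{3.circ}. For $n=s_i$ it gives terms of the same form with a factor $\delta$.

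The second kind consists of $\pm n\eta_3$ and two passive vectors of equal length. Such a triad does not force the active mode, and so it conserves the energy of the two passive ones. For $n=n_j$ it contributes to $\Omega(z)$, and for $n=s_i$ it carries a factor $\delta$. Purely passive triads also carry a factor $\delta$.

Now we choose $M_0$. A \emph{link} from $k^0$ to $k^1$ is an operator \eqref{1.M} with only the two shifts $\pm p$, $p=k^1-k^0$. We use links of two types, whose symbols are complex multiples of the following:
$$
\begin{array}{lll}
k^0=\pm s_i\eta_1,&k^1=n_j\eta_3,&\big((k_1')^2-(k_2')^2\big)\,(k\times\eta_2);\\[2pt]
k^0=\pm n_j\eta_2,&k^1=s_i\eta_1,&k_1'k_2'\,k_2.
\end{array}
$$
These symbols do not vanish at $(k',k)=(k^1,k^0)$, so the coefficient of the coupling $k^0\to k^1$ can be prescribed. Since $\delta\tilde\psi_{k^1}/\psi_{k^1}=\tilde\psi_{k^0}/\psi_{k^0}$, this coupling is independent of $\delta$ after rescaling. Let $M_0$ be the sum of links which produces the terms $c_j\Ree y_j$ and the linear parts of $36n_j^2\ell_j(q)$ in \eqref{3.circ}. The constant terms and the term with $\mathcal R$ define $g$ and $J$.

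We must list the other couplings created by a link. After averaging, a mode on one of the lines $\R\eta_i$ is coupled only to modes on these lines. The vector $p$ lies on none of the lines, so the shift $p$ gives at most one coupling for each ordered pair of distinct lines. The shift $-p$ gives the complex conjugate couplings.

A symbol of the second type vanishes if $k$ or $k'$ belongs to $\R\eta_3$. Besides $k^0\to k^1$, this leaves only the reverse coupling $-k^1\to-k^0$. A symbol of the first type vanishes if $k\in\R\eta_2$. With $s=\pm s_i$ and $n=n_j$ we have
$$
p=n\eta_3-s\eta_1=-n\eta_2-(n+s)\eta_1=s\eta_2+(n+s)\eta_3.
$$
So, apart from $k^0\to k^1$ and its reverse, there are only couplings which start from $(n+s)\eta_1$ and $-(n+s)\eta_3$. These vectors are passive, because $n+s$ is even.

Thus $\widehat M_0$ maps active modes to active modes, and it does not feed the modes $\pm s_i\eta_3$. After rescaling, the reverse couplings are $O(\delta^2)$, and all couplings from passive modes are $O(\delta)$. Hence the rescaled equation differs from \eqref{3.circ} by maps $\mathcal W\to L^2(0,t_1;V')$ which tend to zero regularly. System \eqref{3.circ} consists of a globally solvable ODE and a linear parabolic equation, so the convergence follows as in Lemma \ref{Lem1.wp}.

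It remains to find the absorbing ball. By the above, the passive part $u_*$ of a solution satisfies
$$
\tfrac12\tfrac d{dt}\|u_*\|^2+\|\nabla u_*\|^2=\delta\langle\widehat M_0u_*,u_*\rangle,
$$
so it decays exponentially for small $\delta$. The modes $\pm s_i\eta_3$ decay as well. Let $N_1$, $N_2$, $N_3$ be the Euclidean norms of $(x_j,y_j)_j$, of $(\tilde\psi_{s_i\eta_1},\tilde\psi_{-s_i\eta_2})_i$ and of $z$. The quadratic terms do not change these norms. Once the decaying modes are smaller than $1$, we have
$$
\dot N_1+N_1\le C+E,\qquad\dot N_2+N_2\le C(1+N_1)+E,\qquad\dot N_3+N_3\le C(1+N_2)+E,
$$
where $E=C\delta(N_1+N_2+N_3)$. A weighted sum of these inequalities gives an absorbing ball independent of small $\delta$.
\end{proof}

\begin{lemma}\label{Lem3.tikh}
For every $\eb>0$ the parameters can be chosen so that \eqref{3.circ} is an $\eb$-model.
\end{lemma}
\begin{proof}
Fix the primes $s_i$, and choose $T$ with $e^{-T}<\eb/4$. Put $F_0=\chi\cdot(X/T+\Gamma q)$, where $0\le\chi\le1$ is a cut-off equal to $1$ on $|q|\le8$. Then $(F_0-\Gamma q)\cdot q<0$ for $|q|\ge1$. We apply Lemma \ref{Lem1.net} on a ball outside which $\Gamma q\cdot q>C_0|q|$. This gives $F$ such that $(F-\Gamma q)\cdot q<0$ for \emph{all} $|q|\ge1$, and $T(F-\Gamma q)$ is as close as we wish to $X$ in $C^{r+2}(|q|\le8)$. With $F$ fixed, we let $\min n_j\to\infty$.

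Let $G(q)$ be the point with coordinates
$$
z_j=\ell_j(q),\qquad x_j=\frac1{1+z_j^2},\qquad y_j=\frac{z_j}{1+z_j^2}.
$$
We use the coordinates $q$ and $\zeta=((x,y,z)-G(q),v)$.

The equations for $z_j$ and for $(x_j,y_j)$ have the form $\dot w=\lambda(-w+E(t)w+h(t))$, with $\lambda>0$ and skew-Hermitian $E$. So do their variational equations of all orders. For such an equation, $|w(t)|\le\max(|w(0)|,\sup_{[0,t]}|h|)$. By induction on the order and Gronwall's inequality for $q$, the functions $q,x,y,z$ and their derivatives with respect to the initial data are bounded independently of the $n_j$, on bounded sets of data and times.

In particular, $q(t)$ is uniformly Lipschitz. Applying the same contraction first to $z_j-\ell_j(q)$ and then to $(x_j,y_j)$, we get $(x,y,z)-G(q)\to0$ for $t$ bounded away from zero. Consequently, $q$ converges to the solution of
$$
\dot q=F(q)-\Gamma q+\kappa T^{-1}\mathcal R(q).
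$$
The convergence is uniform on bounded sets, and hence regular.

On a pair of modes coupled by $\Omega$, the derivatives of $v(t)$ of order $m$ with respect to the data carry a factor $C(1+|k|^2t)^me^{-|k|^2t}$. It tends to zero, since $|k|\ge3\min n_j$. On the other modes $v(t)=e^{-tA}v(0)$, and $\|e^{-tA}\|\le e^{-T}$ for $t\ge T$. This proves b), and a) is clear.

For $\kappa=0$, we estimate successively $(x_j,y_j)$, $q$, $z$ and $v$ and obtain an absorbing ball independent of the $n_j$. The flow of $F-\Gamma q$ brings every bounded set into $|q|<2$. So the convergence just proved gives c).
\end{proof}

\begin{theorem}\label{Th3.model}
For every $\eb>0$ there are $M\in\mathfrak M$, a trigonometric polynomial $g$ and a map $J$ such that \eqref{1.eq} is an $\eb$-model and
\begin{equation}\label{3.energy}
\langle Mu,u\rangle\le\tfrac14\|\nabla u\|^2,\qquad u\in V.
\end{equation}
The coordinate $q$ is a linear function of finitely many Fourier coefficients, and $J=0$ for $|q|<3$.
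\end{theorem}
\begin{proof}
By Lemmas \ref{Lem3.circ}, \ref{Lem3.tikh} and \ref{Lem2.open}, equation \eqref{3.av} is an $\eb$-model for small $\delta$. We fix such a $\delta$ for which $\delta M_0$ satisfies \eqref{3.energy}. Then $M=LD+\delta M_0$ satisfies \eqref{3.energy} for every $L$. So, for $\kappa=0$, equations \eqref{3.L} have a common absorbing ball. Let $S_L^\kappa$ and $\widehat S^\kappa$ be the semigroups of \eqref{3.L} and \eqref{3.av}. We claim that
\begin{equation}\label{3.conv}
e^{-tLD}S_L^\kappa(t)\to\widehat S^\kappa(t)\quad\text{regularly as }L\to\infty,
\end{equation}
uniformly for $0<t_0\le t\le t_1$. The derivatives are bounded uniformly in $L$, so it suffices to prove uniform convergence on bounded sets.

Let $L_j\to\infty$ and $u_j\rightharpoonup u_0$ in $H$, and put $w_j(t)=e^{-tL_jD}S^\kappa_{L_j}(t)u_j$. These functions are bounded in $\mathcal W$ and, by the enstrophy estimate, in $L^\infty(t_0,t_1;V)$. Along a subsequence, they converge to some $w$ in $L^2(0,t_1;H^{1/2})$, in $C([0,t_1];V')$ and in $C([t_0,t_1];H)$. Consider the equation for one Fourier coefficient, integrated in time. Replacing $w_j$ by a high Fourier truncation of $w$ changes it by an error which is small uniformly in large $j$. Finitely many terms remain, and the Riemann--Lebesgue lemma removes the non-resonant ones. Thus $w(t)=\widehat S^\kappa(t)u_0$. The same compactness argument shows that $\widehat S^\kappa(t)u_j$ has this limit too, and \eqref{3.conv} follows.

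In the coordinates of the model, $e^{tLD}$ fixes $q$ and acts on $\zeta$ as a linear isometry. It therefore changes neither $\mathcal D$ nor the norm in b). The proof of Lemma \ref{Lem2.open} now shows that \eqref{3.L} is an $\eb$-model for large $L$.
\end{proof}

\section{The limit $K\to\infty$}\label{s4}
We now show that a small part of the operator $M$ can be traded for a rapidly oscillating force. Let $\gamma$ be one of the vectors $(1,0)$, $(1,1)$, $(0,1)$, $(-1,1)$, let $e=\gamma/|\gamma|$, $p\in\Z^2$ and $\vartheta\in\R$. The corresponding \emph{elementary operator} is $M'v=-\PP\divv(\alpha'(x)v)$, where
\begin{equation}\label{4.elem}
\alpha'(x)v=\tfrac45|\gamma|\sin(p\cdot x+\vartheta)\,\big((3e-e^\perp)\cdot v\big)\,(e\otimes e-e^\perp\otimes e^\perp).
\end{equation}
Fix such an operator and a number $\theta\in(0,1]$. For a large integer $K$ we put
$$
a=(\theta/K)^{1/4},\qquad m_1=K\gamma,\qquad m_2=K\gamma^\perp,\qquad m_3=p-2m_1-m_2.
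$$
For $n\in\Z^3$, let $|n|=\sum|n_i|$, $m_n=\sum n_im_i$, $\mu_n=m_n/K$ and $E_n(x)=e^{i(m_n\cdot x+n_3\vartheta)}$. The index $n_*=(2,1,1)$ has the low frequency $m_{n_*}=p$. In contrast, $|\mu_n|^2\ge1/2$ for large $K$ and all $n$ in
$$
\mathcal I=\{n:\ 1\le|n|\le4,\ n\ne\pm n_*\}.
$$
Given $M\in\mathfrak M$ and a trigonometric polynomial $g$, we define
\begin{equation}\label{4.force}
U=a\sum_{|n|=1}\nabla^\perp E_n,\qquad g_K=g+AU+B(U,U)-MU,
\end{equation}
and consider the equation
\begin{equation}\label{4.eq}
\Dt u+Au+B(u,u)=Mu+g_K+\kappa J(u).
\end{equation}
Throughout this section the constants $C$ are \emph{absolute}. In particular, they do not depend on $M,g,p,\theta$, while $K$ is taken large depending on these data.

The oscillating part of the solution will be described by amplitudes $w=(w_n)_{n\in\mathcal I}$ with $w_{-n}=\bar w_n$. Let $P$ be the Fourier multiplier $\varrho(k/K)$, where $\varrho$ is a fixed smooth, real, even function, equal to $1$ near zero and supported in the disc of radius $1/4$. With a constant $\Lambda\ge1$ to be fixed shortly, we set
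$$
W[w]=\sum_{n\in\mathcal I}\lambda_n\nabla^\perp(E_nPw_n),\qquad\lambda_n=a^{|n|}\Lambda^{|n|-1}.
$$
For $a\Lambda\le1$ we have
\begin{equation}\label{4.W}
\|W[w]\|_{L^s}\le CKa\|w\|_{L^s},\quad 2\le s\le\infty,\qquad\|W[w]\|_{V'}\le Ca\|Pw\|.
\end{equation}
Also $U=W[w^0]$, where $w_n^0=1$ for $|n|=1$ and $w^0_n=0$ otherwise. For $l\in\mathcal I$ and $s\in\R^2$, put
\begin{gather*}
Q_l(w)=\frac1{2\lambda_l}\sum_{n+n'=l}b(\mu_n,\mu_{n'})\lambda_n\lambda_{n'}w_nw_{n'},\\
\Phi_l(s,w)=|\mu_l|^2(w_l-w_l^0)+i(\mu_l\cdot s)w_l-Q_l(w)+Q_l(w^0),
\end{gather*}
and define the stress
\begin{equation}\label{4.sigma}
\sigma(x,w)=-\sum_{n+n'\notin\mathcal I}\lambda_n\lambda_{n'}w_nw_{n'}E_{n+n'}(x)\,m_n^\perp\otimes m_{n'}^\perp.
\end{equation}
In all these sums $n,n'\in\mathcal I$.

Observe that
\begin{equation}\label{4.weights}
\lambda_n\lambda_{n'}/\lambda_{n+n'}=\Lambda^{-1}(a\Lambda)^{|n|+|n'|-|n+n'|}\le\Lambda^{-1}.
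\end{equation}
Hence we can fix absolute constants, first $R>|w^0|$ and then $\Lambda$, such that $Q$ is $\frac14$-Lipschitz on the ball $|w|\le R$ and $\Ree\,\Phi(s,w)\cdot\bar w>0$ on its boundary. On this ball,
\begin{equation}\label{4.mon}
\Ree\,\big(\Phi(s,w)-\Phi(s,w')\big)\cdot\overline{(w-w')}\ge\tfrac14|w-w'|^2,\qquad|D_s\Phi|\le C.
\end{equation}
By Brouwer's theorem and \eqref{4.mon}, $\Phi(s,\cdot)$ has a unique zero $w^*(s)$ in the ball. It is smooth in $s$, with $w^*(0)=w^0$ and $|Dw^*|\le C$.

\begin{lemma}\label{Lem4.res}
Let $v\in V$ and $w$ be smooth, $|w|\le R$, and let $W=W[w]$. Then
\begin{multline}\label{4.res}
A(W-U)+B(v,W)+B(W,v)+B(W,W)-B(U,U)\\
=W\big[v\cdot\nabla w-\Delta w+K^2\Phi(v/K,w)\big]+\PP\divv\big(\sigma(x,w)-\sigma(x,w^0)\big)+\mathcal E,
\end{multline}
where $\|\mathcal E\|_{V'}\le Ca(\|\nabla v\|+K\|\nabla w\|)$.
\end{lemma}
\begin{proof}
First, $AW=W[(|m_n|^2w_n-\Delta w_n-2im_n\cdot\nabla w_n)_n]$. By \eqref{4.W}, the last summand contributes at most $CaK\|\nabla w\|$ to the error.

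Second, $W=\nabla^\perp\Psi$ with $|\Psi|\le Ca$. For a test function $\phi\in V$, integration by parts gives
$$
|\langle B(W,v),\phi\rangle|=\Big|\sum_i\int\Psi\,\nabla^\perp\phi_i\cdot\nabla v_i\Big|\le Ca\|\nabla v\|\|\nabla\phi\|.
$$

Third, we treat $B(v,W)$ by a commutator argument in the spirit of \cite{CET}. We have $\nabla^\perp(E_nPh)=G_n*(E_nh)$, where $G_n$ is a Schwartz kernel on $\R^2$ with $\int|z|^2|\nabla G_n|\,dz\le C$. So the difference between $v\cdot\nabla W$ and $W[(v\cdot\nabla w_n+i(m_n\cdot v)w_n)_n]$ is $\sum\lambda_n[v\cdot\nabla,G_n*](E_nw_n)$. Tested with $\phi$, the $n$th commutator equals
$$
\iint(E_nw_n)(y)\,\phi(y+z)\cdot\big((v(y+z)-v(y))\cdot\nabla\big)G_n(z)\,dz\,dy.
$$
Since $\divv v=0$, we may replace $\phi(y+z)$ by $\phi(y+z)-\phi(y)$. The sum is therefore bounded by $Ca\|\nabla v\|\|\nabla\phi\|$.

Finally, $W$ differs from $\sum i\lambda_nm_n^\perp E_nw_n$ by at most $Ca\|\nabla w\|$ in $L^2$, and both fields are bounded by $CKa$. Thus, up to an error $CKa^2\|\nabla w\|$ in $L^2$,
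$$
W\otimes W=\sum_lE_lT_l,\qquad T_l=-\sum_{n+n'=l}\lambda_n\lambda_{n'}w_nw_{n'}\,m_n^\perp\otimes m_{n'}^\perp.
$$
The terms with $l\notin\mathcal I$ form $\sigma$. For a constant symmetric matrix $T$ we have $\PP\divv(Te^{ik\cdot x})=c_k(T)e_k$, where $c_k(T)=k^\perp\cdot Tk/|k|^2$ and $c_0=0$. If $l\in\mathcal I$, then
$$
|c_{m_l+k}(T)-\varrho(k/K)c_{m_l}(T)|\le C|T||k|/K\qquad\text{for all }k\in\Z^2.
$$
By Parseval's identity, $\PP\divv(E_lT_l)$ differs from $\nabla^\perp(E_lPc_{m_l}(T_l))$ in $V'$ by at most $C\|\nabla T_l\|/K\le CKa^2\|\nabla w\|$. Symmetrization in $n,n'$ gives $c_{m_l}(T_l)=-K^2\lambda_lQ_l(w)$. All these errors vanish for $w=w^0$, and \eqref{4.res} follows.
\end{proof}

The next theorem is the main estimate of the paper. Note that it places no restriction on the skew-symmetric part of $M$.

\begin{theorem}\label{Th4.dis}
There is an absolute constant $\theta_0>0$ with the following property. Let $\theta\le\theta_0$ and $\langle Mv,v\rangle\le\frac12\|\nabla v\|^2$ on $V$. Then, for all large $K$, every solution of \eqref{4.eq} with $\kappa=0$ satisfies
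\begin{equation}\label{4.dis}
\|u(t)-U\|^2\le C\|u(0)-U\|^2e^{-t/4}+C(1+\|g\|^2).
\end{equation}
\end{theorem}
\begin{proof}
By density, we may assume that $u$ is smooth. We define $w$ and $v$ by
\begin{equation}\label{4.w}
\Dt w+v\cdot\nabla w-\Delta w+K^2\Phi(v/K,w)=0,\qquad v=u-W[w],\qquad w|_{t=0}=w^0.
\end{equation}
This is a semilinear parabolic system for $w$, in which $W[\cdot]$ has finite rank. The maximum principle for $|w|^2$ gives $|w|\le R$. Hence the solution is smooth and exists for all time. Put
$$
\rho=w-w^*(Pv/K),\qquad\mathcal Y^2=K^2\|\nabla w\|^2+K^3\|\rho\|^2,
$$
and note that $|\rho|\le2R$.

{\it Step 1. The stress.} The terms of \eqref{4.sigma} with $|n|=1$ and $n'=-n$ add up to $a^2\sum_{|n|=1}|w_n|^2m_n^\perp\otimes m_n^\perp$. All other terms have $|n|+|n'|\ge4$, so their coefficients are at most $CK^2a^4=C\theta K$. For $|n|=1$, the coefficients of $Q_n$ are $O(a^2)$ by \eqref{4.weights}, and therefore
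$$
w_n^*(s)=\frac{|\mu_n|^2}{|\mu_n|^2+i\mu_n\cdot s}+O(a^2|s|).
$$
It follows that $\sigma(x,w^*(v/K))-\sigma(x,w^0)=\Sigma(v)+O(\theta|v|)$, where
$$
\Sigma(v)=-a^2\sum_{|n|=1}\frac{(m_n\cdot v)^2}{|m_n|^4+(m_n\cdot v)^2}\,m_n^\perp\otimes m_n^\perp,\qquad|\Sigma(v)|\le CK^{1/2}|v|.
$$
The stress $\Sigma$ is large, but it does no work. Indeed, $\divv v=0$ implies $m^\perp\otimes m^\perp:\nabla v=-m\cdot\nabla(m\cdot v)$, so each term of $\Sigma(v):\nabla v$ is a derivative, and
\begin{equation}\label{4.work}
\int\Sigma(v):\nabla v=0.
\end{equation}

The function $\sigma$ is Lipschitz in $w$ with constant $CK^2a^2=C\theta^{1/2}K^{3/2}$, and
$$
\|w-w^*(v/K)\|\le\|\rho\|+CK^{-2}\|\nabla v\|,\qquad\|W[w]-U\|\le Ca(\|v\|+K\|\rho\|).
$$
Since $a\to0$, equations \eqref{4.force}, \eqref{4.eq}, \eqref{4.res} and \eqref{4.w} give, for large $K$,
\begin{equation}\label{4.v}
\begin{gathered}
\Dt v+Av+B(v,v)=Mv+g-\PP\divv\Sigma(v)+\mathcal E_1,\\
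\|\mathcal E_1\|_{V'}\le C\theta^{1/2}(\|\nabla v\|+\mathcal Y).
\end{gathered}
\end{equation}
Here $\mathcal E_1$ includes $M(W[w]-U)$, whose factor $a$ absorbs the norm of $M$. We multiply \eqref{4.v} by $v$ and use \eqref{4.work}:
\begin{equation}\label{4.e1}
\tfrac d{dt}\|v\|^2+\tfrac12\|\nabla v\|^2\le2\|g\|^2+C\theta^{1/2}(\|\nabla v\|^2+\mathcal Y^2).
\end{equation}
Equation \eqref{4.v} also shows that, for large $K$,
\begin{equation}\label{4.acc0}
\|\Dt v+B(v,v)\|_{V'}\le C\big(K^{1/2}\|\nabla v\|+\mathcal Y+\|g\|\big).
\end{equation}

{\it Step 2. The gradient of $w$.} We multiply \eqref{4.w} by $-\Delta\bar w$ and use \eqref{4.mon}:
$$
\tfrac12\tfrac d{dt}\|\nabla w\|^2+\|\Delta w\|^2+\tfrac14K^2\|\nabla w\|^2\le C\|\nabla v\|\big(\|\nabla w\|_{L^4}^2+K\|\nabla w\|\big).
$$
By the Gagliardo--Nirenberg inequality, $\|\nabla w\|^2_{L^4}\le C\|w\|_{L^\infty}\|\Delta w\|\le C\|\Delta w\|$. Hence
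\begin{equation}\label{4.e2}
\tfrac d{dt}\|\nabla w\|^2+\tfrac14K^2\|\nabla w\|^2\le C\|\nabla v\|^2.
\end{equation}

{\it Step 3. The deviation $\rho$.} Write $D_t=\Dt+v\cdot\nabla$ and $w^*=w^*(Pv/K)$. Then
$$
\|\nabla w^*\|\le\frac CK\|\nabla v\|,\qquad\|\Phi(v/K,w^*)\|\le\frac C{K^2}\|\nabla v\|,\qquad|D_tw^*|\le\frac CK|D_tPv|.
$$
Multiplying \eqref{4.w} by $\bar\rho$ and using \eqref{4.mon}, we get
\begin{equation}\label{4.rho}
\tfrac12\tfrac d{dt}\|\rho\|^2+\tfrac14K^2\|\rho\|^2\le\frac C{K^2}\|\nabla v\|^2+C\|\nabla v\|\|\rho\|+\frac CK\|D_tPv\|\|\rho\|.
\end{equation}
We split the acceleration as
$$
D_tPv=P\big(\Dt v+B(v,v)\big)+P(1-\PP)(v\cdot\nabla v)+[v\cdot\nabla,P]v.
$$
The norm of the first term is at most $CK$ times the left-hand side of \eqref{4.acc0}. In the second term, $(1-\PP)(v\cdot\nabla v)=-2\nabla\Delta^{-1}\det\nabla v$, and Wente's inequality \cite{wen,CLMS} states that
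$$
\|\nabla\Delta^{-1}\det\nabla v\|\le C\|\nabla v\|^2.
$$
For the third term, let $G$ be the kernel of $P$ and $\delta_zv=v(\cdot-z)-v$. Since $\divv v=0$, this term equals $-\int(\delta_zv\cdot\nabla G(z))\,\delta_zv\,dz$. We have $\|\delta_zv\|_{L^4}^2\le C|z|\|\nabla v\|^2$ and $\int|z||\nabla G|\le C$, so its norm is also at most $C\|\nabla v\|^2$.

In \eqref{4.rho} we combine these two quadratic bounds with $\|\rho\|\le2R$, and we apply Young's inequality to the remaining terms. After multiplication by $2K$, this gives
\begin{equation}\label{4.e3}
K\tfrac d{dt}\|\rho\|^2+\tfrac14K^3\|\rho\|^2\le C\|\nabla v\|^2+CK^{-1}(\mathcal Y^2+\|g\|^2).
\end{equation}

{\it Step 4. Conclusion.} For large $K$, the sum of \eqref{4.e2} and \eqref{4.e3} gives
$$
K^{-2}\tfrac d{dt}\mathcal Y^2+\tfrac18\mathcal Y^2\le C_1\|\nabla v\|^2+1,
$$
with an absolute constant $C_1\ge1$. We multiply this by $1/(8C_1)$ and add it to \eqref{4.e1}. If $\theta$ is below an absolute constant, the function $\mathcal H=\|v\|^2+\mathcal Y^2/(8C_1K^2)$ satisfies
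$$
\tfrac d{dt}\mathcal H+\tfrac14\mathcal H\le2\|g\|^2+1,\qquad\mathcal H(0)\le C\|u(0)-U\|^2.
$$
So $\|v(t)\|^2$ is bounded by the right-hand side of \eqref{4.dis}. Finally, multiplying \eqref{4.w} by $\overline{w-w^0}$ gives
$$
\tfrac d{dt}\|w-w^0\|^2+\tfrac14K^2\|w-w^0\|^2\le C\|v\|^2.
$$
Hence $K^2\|w-w^0\|^2$ obeys the same bound. Since $\|u-U\|\le\|v\|+CKa\|w-w^0\|$, estimate \eqref{4.dis} is proved.
\end{proof}

It remains to identify the limit dynamics on bounded sets. Let $S_K^\kappa$ be the semigroups of \eqref{4.eq}.

\begin{proposition}\label{Prop4.conv}
As $K\to\infty$, the maps $u_0\mapsto S^\kappa_K(t)(U+u_0)-U$ converge regularly, uniformly on bounded time intervals, to the solution operators of
\begin{equation}\label{4.lim}
\Dt u+Au+B(u,u)=(M+\theta M')u+g+\kappa J(u).
\end{equation}
\end{proposition}
\begin{proof}
We introduce the linear corrector $\mathcal Cv=W[w']$, where $w'=K^{-1}Dw^*(0)v$. By \eqref{4.W} and the bound $\|Pv\|\le CK\|v\|_{V'}$, its norm is at most $Ca$ in each of the spaces $H$, $L^4$ and $V'$. Apply \eqref{4.res} to $(\tau v,w^0+\tau w')$ with smooth $v$, divide by $\tau$ and let $\tau\to0$. Since $\|W[\Delta w']\|_{V'}\le Ca\|\nabla v\|$, we obtain
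\begin{equation}\label{4.lin}
A\mathcal Cv+B(U,v+\mathcal Cv)+B(v+\mathcal Cv,U)=\PP\divv\big(D_w\sigma(x,w^0)w'\big)+\mathcal E_2v,
\end{equation}
where $\|\mathcal E_2\|_{V\to V'}\le Ca$.

We claim that $D_w\sigma(x,w^0)w'=\theta\alpha'(x)v+o(|v|)$ as $K\to\infty$, uniformly in $x$. The vector $w'$ solves
$$
|\mu_n|^2w'_n-DQ_n(w^0)w'=-iK^{-1}(\mu_n\cdot v)w_n^0.
$$
The matrix of this system is real, so all $w_n'$ are purely imaginary. Hence the terms of \eqref{4.sigma} with $n+n'=0$ do not contribute. The terms with $|n+n'|\ge5$ contribute $O(Ka^5|v|)=o(|v|)$. What is left are the terms with $n+n'=\pm n_*$ and $\{|n|,|n'|\}=\{1,3\}$.

We compute these for $\gamma=(1,0)$. Then $\mu_n\to\xi_n=(n_1-2n_3,n_2-n_3)$. Write $\lambda_nw_n'=-iK^{-1}a^{|n|}(h_n+o(|v|))$. By \eqref{4.weights}, only the terms of $Q_l$ with $|n|+|n'|=|l|$ survive in the limit. So, for indices with non-negative entries,
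$$
|\xi_n|^2h_n=\xi_n\cdot v\quad(|n|=1),\qquad|\xi_n|^2h_n=\sum_{l}b(\xi_l,\xi_{n-l})h_{n-l}\quad(|n|\ge2),
$$
where $l$ runs over the coordinate vectors with $l\le n$. Thus $h_{100}=v_1$ and $h_{001}=-(2v_1+v_2)/5$. Since $b$ vanishes for parallel vectors and for vectors of equal length, $h_{200}=h_{110}=h_{210}=0$. Further,
$$
b(\xi_{100},\xi_{001})=-2,\quad b(\xi_{100},\xi_{101})=-1,\quad b(\xi_{010},\xi_{101})=1,\quad b(\xi_{100},\xi_{011})=0,
$$
which gives
$$
h_{111}=-h_{201}=h_{101}=-(3v_1-v_2)/5.
$$
The coefficient of $E_{n_*}$ in $D_w\sigma(x,w^0)w'$ therefore tends to
$$
-2i\theta\big(h_{111}\,\xi_{100}^\perp\otimes\xi_{100}^\perp+h_{201}\,\xi_{010}^\perp\otimes\xi_{010}^\perp\big)=-\tfrac{2i\theta}5(3v_1-v_2)\operatorname{diag}(1,-1).
$$
Adding the complex conjugate term, we get $\theta\alpha'(x)v$. The computation is covariant under rotations and homogeneous of degree one in $\gamma$. So the claim holds for all four values of $\gamma$.

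Now substitute $u=U+y+\mathcal Cy$ in \eqref{4.eq}. The fields $U$ and $\mathcal Cy$ contain only frequencies larger than $K/4$, so $J(u)=J(y)$ for large $K$. By \eqref{4.lin} and the claim, the equation for $y$ is \eqref{4.lim} with the additional terms
$$
-\mathcal C\Dt y+M\mathcal Cy+B(y,y)-B(y+\mathcal Cy,y+\mathcal Cy)+\mathcal E_3y,\qquad\|\mathcal E_3\|_{V\to V'}\to0.
$$
By \eqref{1.B} and the bounds for $\mathcal C$, these terms tend to zero regularly as maps from $\mathcal W$ to $L^2(0,t_1;V')$. Since $1+\mathcal C$ tends to the identity in the operator norm of $H$, Lemma \ref{Lem1.wp} completes the proof.
\end{proof}

\begin{corollary}\label{Cor4.step}
Let $\theta\le\theta_0$ and $\langle Mv,v\rangle\le\frac12\|\nabla v\|^2$ on $V$. If \eqref{4.lim} is an $\eb$-model, with $q$ and $J$ as in Theorem \ref{Th3.model}, then so is \eqref{4.eq} for large $K$, with the same $q$ and $J$.
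\end{corollary}
\begin{proof}
By Theorem \ref{Th4.dis} and Proposition \ref{Prop4.conv}, Lemma \ref{Lem2.open} applies in the variable $u-U$. For large $K$, the translation by $U$ does not change $q$.
\end{proof}

\section{Reduction to the Navier--Stokes case}\label{s5}
We can now remove the operator $M$ altogether.

\begin{lemma}\label{Lem5.span}
Every $M\in\mathfrak M$ is a finite sum $\sum\theta_lM_l'$, with $\theta_l>0$ and elementary operators $M'_l$.
\end{lemma}
\begin{proof}
We identify both vectors and symmetric traceless matrices with complex numbers, so that $e\otimes e-e^\perp\otimes e^\perp$ corresponds to $e^2$. Up to a scalar factor, the map \eqref{4.elem} is then
$$
v\mapsto(3+i)e\,v+(3-i)e^3\,\bar v.
$$
The four vectors $(e,e^3)\in\mathbb C^2$ with $e=\exp(ij\pi/4)$, $j=0,1,2,3$, are linearly independent over $\R$. Indeed, a dependence would give a real polynomial of degree at most three vanishing at all four primitive eighth roots of unity. So these four maps form a basis of the space in which $\alpha$ takes its values. Finally, every real trigonometric polynomial is a positive combination of functions $\sin(p\cdot x+\vartheta)$.
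\end{proof}

\begin{theorem}\label{Th5.main}
Let $\nu>0$, $d,r\ge1$ and $\eb_0>0$. Let $X$ be a smooth vector field on the closed unit ball $\BB\subset\R^d$ pointing strictly inward. Then there is a non-empty open set of time-independent forces $f\in H$, containing trigonometric polynomials, for which the semigroup $S(t)$ of the Navier--Stokes equations \eqref{0.ns} has the following properties. There exist $T>0$, a $C^r$ embedding $\iota:\BB\to H$ and an inward pointing field $Y$ with $\|Y-X\|_{C^r(\BB)}<\eb_0$, such that:

1) $S(t)\iota(q)=\iota(\varphi^Y_{t/T}(q))$ for all $q\in\BB$ and $t\ge0$.

2) For every $u_0\in H$ there are $t_0\ge0$ and $q\in\BB$ such that
$$
\|S(t_0+t)u_0-S(t)\iota(q)\|\le Ce^{-ct},\qquad t\ge0.
$$
Here $C,c>0$ do not depend on $u_0$, and $t_0$ is bounded on bounded sets.

3) The global attractor of \eqref{0.ns} is $\iota(\mathcal A_Y)$.

4) If a compact invariant set $\mathcal N$ of $Y$ is asymptotically stable and its basin is dense in $\BB$, then $\iota(\mathcal N)$ is asymptotically stable and its basin is open and dense in $H$.
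\end{theorem}
\begin{proof}
We may take $\nu=1$. Choose $\eb$ by Proposition \ref{Prop2.im}, and then $M$, $g$, $J$ by Theorem \ref{Th3.model}. Write $M=\sum_{l=1}^{l_0}\theta_lM'_l$ as in Lemma \ref{Lem5.span}. We repeat the list $\theta_1M_1'/N,\dots,\theta_{l_0}M'_{l_0}/N$ a total of $N$ times, and denote the partial sums of the resulting list by
$$
0=M^{(0)},\ M^{(1)},\ \dots,\ M^{(Nl_0)}=M.
$$
Each partial sum is within $O(1/N)$ of $\lambda M$, for some $\lambda\in[0,1]$, in the norm of operators $V\to V'$. By \eqref{3.energy}, we can therefore fix $N$ so that $\theta_l/N\le\theta_0$ for all $l$ and $\langle M^{(j)}v,v\rangle\le\frac12\|\nabla v\|^2$ for all $j$.

Suppose that \eqref{1.eq} with the operator $M^{(j)}$ is an $\eb$-model for some trigonometric polynomial force. By Corollary \ref{Cor4.step}, the same is true for $M^{(j-1)}$, with the force \eqref{4.force}. After $Nl_0$ steps we reach the operator $0$. For this operator and $\kappa=0$, equation \eqref{1.eq} is \eqref{0.ns}.

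By Lemmas \ref{Lem1.wp} and \ref{Lem2.open}, all nearby forces in $H$ also give $\eb$-models. The derivatives of $S(t)$ have dense range, by backward uniqueness for the adjoint linearized equation, see \cite{CF,tem}. All assertions now follow from Proposition \ref{Prop2.im}.
\end{proof}

\begin{corollary}\label{Cor5.anosov}
For every $\nu>0$ and $m\in\mathbb N$ there is a non-empty open set of forces $f\in H$ for which \eqref{0.ns} has the following properties:

1) There is a closed invariant $C^1$ manifold $\mathcal N_f$ of dimension at least $m$, on which the flow is a transitive Anosov flow.

2) There are finitely many steady states, and all of them are unstable. Every solution tends either to $\mathcal N_f$ or to one of them.

3) The manifold $\mathcal N_f$ is asymptotically stable, its basin is open and dense in $H$, and it lies in every non-empty asymptotically stable compact invariant set.
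\end{corollary}
\begin{proof}
Let $\mathcal N$ be the suspension of a hyperbolic toral automorphism, with $\dim\mathcal N\ge m$. We embed it in the interior of $\BB$ with codimension at least two. Choose a smooth function $\mathcal V$ on $\BB$ which equals $\operatorname{dist}^2(\cdot,\mathcal N)$ near $\mathcal N$, has $\partial\BB$ as a regular top level, and has only non-degenerate critical points outside $\mathcal N$. The complement of a tube around $\mathcal N$ is connected, so we may assume that none of these points is a local minimum \cite[Theorem 8.1]{mil}. We extend the Anosov field to a field $X_1$ supported in the tube and tangent to the levels of $\mathcal V$, and put $X=-\nabla\mathcal V+\beta X_1$ with small $\beta>0$.

Then $\mathcal N$ is normally attracting. The chain recurrent set of $X$ is hyperbolic, and consists of $\mathcal N$ and finitely many equilibria, none of which is a sink. By the persistence of normally hyperbolic manifolds \cite{HPS} and the $\Omega$-stability theorem \cite{PS}, every field $Y$ which is $C^1$-close to $X$ has the same structure, with a manifold $\mathcal N_Y$ carrying a transitive Anosov flow. The stable manifolds of the equilibria have positive codimension, so the basin of $\mathcal N_Y$ is dense.

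We apply Theorem \ref{Th5.main} and put $\mathcal N_f=\iota(\mathcal N_Y)$. It remains to check the last claim of 3). A non-empty asymptotically stable compact invariant set has an open basin, which meets the basin of $\mathcal N_f$. So this set meets $\mathcal N_f$, and by stability and transitivity it contains $\mathcal N_f$.
\end{proof}

\begin{remark}
After the scaling which normalizes $\|f\|=1$, Corollary \ref{Cor5.anosov} gives steady forces and viscosities $\nu_m\to0$ for which the \emph{smallest} dimension of a minimal attractor tends to infinity. The force changes with $m$, so Kolmogorov's question for one fixed force is not answered here. Likewise, Theorem \ref{Th5.main} describes which inertial forms occur, and does not assert that an inertial manifold exists for every force. The number of scales is very large, and we have made no attempt to estimate the Grashof number.
\end{remark}

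\end{document}
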